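\documentclass[11pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmP}{Theorem 1$'$}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Supercritical elliptic problems on domains with a hole:\\ non existence in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study positive solutions of $-\Delta u=u^p$ in $\Om\subset\R^N$ with $u=0$ on $\partial\Om$. For every $N\ge3$ and every $p>5$ we construct a smooth bounded domain, diffeomorphic to an annulus, on which there is no positive solution. The same is then true for all nearby exponents and domains.

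We also show that the domain can have any number of small holes and can agree with the unit ball outside an arbitrarily small set. So a hole, which produces a solution at the critical exponent, need not produce one when $p>5$, in any dimension.
\end{abstract}

\noindent{\it\footnotesize 2020 Mathematics Subject Classification.} {\footnotesize 35J61, 35B33, 35B45.}

\section{Introduction}

This paper concerns positive classical solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{rcll}-\Delta u&=&u^p&\mbox{in }\Om,\\ u&=&0&\mbox{on }\partial\Om,\end{array}\right.
\end{equation}
where $\Om$ is a smooth bounded domain in $\R^N$, $N\ge3$, and $p>\frac{N+2}{N-2}$. We say that $\Om$ \emph{has a hole} if its complement has a bounded component.

Pohozaev's identity rules out solutions on star shaped domains, whereas a round annulus carries a radial solution for every $p>1$ \cite{KW}. When $p=\frac{N+2}{N-2}$ any hole gives a solution. This was shown by Coron \cite{Co} for small holes, and by Bahri and Coron \cite{BC} for all domains with nontrivial $\mathbb Z_2$ homology. Rabinowitz asked whether topology still forces existence above the critical exponent, see \cite{Br}. Passaseo \cite{Pas} showed that it need not, using tubes around a sphere $S^k$ with $1\le k\le N-3$. Further examples are in \cite{CFP,MP}. None of these domains has a hole, and the results on domains with a hole point towards existence.

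\begin{thmA}[del Pino and Wei \cite{DW}]
There are exponents $p_1<p_2<\cdots$, tending to infinity, with the following property. Let $p>\frac{N+2}{N-2}$ be none of them, let $\mathcal D$ be a smooth bounded domain and let $P\in\mathcal D$. Then (\ref{eq}) has a positive solution on $\mathcal D\setminus \overline{B_\delta(P)}$ for all small $\delta>0$.
\end{thmA}

Cowan \cite{Cow} showed that the hole can be deformed in the related exterior problem. Outside a sequence of resonant exponents, there is a fast decay solution in the exterior of any small perturbation of the ball. For slightly supercritical $p$ see \cite{DFM,DDMW}, and for symmetric annular domains see \cite{CM}. These works leave open whether a hole of arbitrary shape gives a solution, at least away from resonances. Our first result shows that it does not.

\begin{thm}\label{main}
Let $N\ge3$ and $p>5$. There is a smooth bounded domain $\Om\subset\R^N$, diffeomorphic to an annulus, on which (\ref{eq}) has no positive classical solution. The same holds for all exponents close to $p$ and all domains $C^3$ close to $\Om$.
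\end{thm}

No assumption is made on the symmetry, energy or Morse index of the solutions. Since a whole interval of exponents is excluded, this is not a resonance of the kind seen in Theorem A. Our second result shows that it does not help to make the holes small.

\begin{thm}\label{main2}
Let $N\ge3$, $p>5$ and $h\ge1$. Let $\mathcal D\subset \R^N$ be a smooth bounded convex domain and $B$ a ball centered on $\partial\mathcal D$. There is a smooth domain $\Om$ with $\Om\setminus B=\mathcal D\setminus B$, diffeomorphic to a ball with $h$ holes, on which (\ref{eq}) has no positive classical solution.
\end{thm}

\begin{remark}\rm
Passaseo's method cannot give these results. It needs an outward pointing field $X$ with $DX(\xi,\xi)<(\frac12-\frac1{p+1})\dv X$ for unit vectors $\xi$. The backward flow of such a field shrinks the area of every hypersurface to zero, which is impossible for one that encloses a hole.
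\end{remark}

\begin{remark}\rm
For $N=3$ the theorems cover every supercritical exponent. For $N\ge4$ we do not know what happens when $\frac{N+2}{N-2}<p\le5$. We also do not decide whether every smooth exterior domain has a fast decay solution.
\end{remark}

The proof is an induction on the dimension. From an annular domain in $\R^n$ we form a slender spindle in $\R^{n+1}$ having it as cross section. We show that a solution cannot begin part way along the spindle, so it must be singular at the tips. Blowing up at a tip lowers the dimension by one. In dimension three this descent stops, and there we show that singular solutions are absent from a generic domain.

Several ideas are borrowed. Proposition \ref{sym} adapts the comparison of intervals in superlevel sets from the preprint \cite{OAI} on the Lane--Emden conjecture, which is close to continuous Steiner symmetrization \cite{Brock}. No result of \cite{OAI} is assumed. Our estimates rest on Pacard's regularity theory \cite{Pac}, a dimension estimate from \cite{ADHR}, and the translation identity of \cite{EL}. That a singular solution in $\R^3$ satisfies one condition too many is familiar from the Gelfand problem \cite{Re}. The transversality argument is in the spirit of \cite{He}.

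In Section 2 we prove Theorem 1$'$, which reduces Theorem \ref{main} to two statements in dimension three, and we deduce Theorem \ref{main2}. Section 3 proves those two statements. The a priori estimates are proved in the appendix.

\section{The induction argument}

Throughout $p>5$, and we put
\[
m=\frac2{p-1}<\frac12,\quad \kappa=\frac12-\frac1{p+1}>\frac13,\quad F(u)=\frac{u^{p+1}}{p+1},\quad e(u)=|\nabla u|^2+u^{p+1}.
\]
When the ambient space is $\R^n$, $n\ge3$, we write $d=n-2-2m$.

Limits of classical solutions may be singular, so we work in a larger class. Let $\Om\subset\R^n$ be open and let $\Gamma$ be the smooth part of its boundary. Let $u\ge0$ be a weak solution of $-\Delta u=u^p$ which is in $H^1\cap L^{p+1}$ near each point of $\Om\cup\Gamma$ and vanishes on $\Gamma$. We call $u$ \emph{stationary} if $\partial_\nu u\in L^2_{loc}(\Gamma)$ and
\begin{equation}\label{poh}
\int_\Om DX(\nabla u,\nabla u)-\Big(\frac12|\nabla u|^2-F(u)\Big)\dv X\ \ge\ \frac12\int_\Gamma(\partial_\nu u)^2X\cdot\nu
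\end{equation}
for all smooth fields $X$ with compact support in $\Om\cup\Gamma$ and $X\cdot\nu\ge0$. For fields tangent to $\Gamma$ the left side is then zero. Classical solutions are stationary. From now on \emph{solution} means stationary solution.

We say that a domain has \emph{bounded geometry} in a ball if, after scaling to unit size, its boundary there is given by graphs with uniform $C^3$ bounds at a uniform scale. The boundary may be empty. Sheets of the domain which come close to one another are treated separately.

\begin{thmB}
Suppose $\Om$ has bounded geometry in $B_2$ and $u$ is a solution. Integrals are over the part of a ball lying in $\Om$.
\begin{itemize}
\item[(a)] $\int_{B_1}e(u)\le C$.
\item[(b)] For each $\eta>0$ there is $\E>0$ such that $\int_{B_2}u\le\E$ implies $\int_{B_1}u^{p+1}\le\eta\int_{B_2}(e(u)+u^2)$.
\item[(c)] $u$ is smooth in $\Om$ outside a closed set of locally finite $\HH^d$ measure. If $n=3$ then $u$ is $C^2$ near $\Gamma$.
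\item[(d)] A sequence of solutions, on domains converging in $C^3$, has a subsequence converging to a solution strongly in $H^1\cap L^{p+1}$, locally up to the boundary. The convergence is $C^{2,1/2}$ near interior points where the limit is bounded, and also near $\Gamma$ if $n=3$.
\end{itemize}
The constants are locally uniform in $p$, and in (d) the exponent may vary.
\end{thmB}

The proof is in the appendix. We use part (b) in the following form. Let $\rho>0$ be a $\frac14$-Lipschitz function for which Hardy's inequality $\int w^2\rho^{-2}\le C\int|\nabla w|^2$ holds on $H^1_0(\Om)$. Suppose that $\Om$ has bounded geometry in $B_{\rho(x)}(x)$ for $x$ outside a set $Z$, and put
\[
[u](x)=\rho(x)^{m-n}\int_{B_{\rho(x)}(x)\cap\Om}u .
\]

\begin{lemma}\label{agmon}
There are $\E,\gamma,C>0$, depending only on $n$, $p$ and the constants just mentioned, such that
\[
\int_\Om W^2e(u)\le C\int_{Z\cup\{[u]>\E\}}W^2u^{p+1}
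\]
whenever $u$ is a solution, $W>0$, $\rho|\nabla W|\le\gamma W$ and $Wu\in H^1_0(\Om)$.
\end{lemma}

\begin{proof}
The equation gives $\int|\nabla(uW)|^2=\int u^{p+1}W^2+\int u^2|\nabla W|^2$. For small $\gamma$, Hardy's inequality then gives $\int W^2(e(u)+u^2\rho^{-2})\le C\int W^2u^{p+1}$. By Theorem B(b) and a covering, the part of the last integral outside $Z\cup\{[u]>\E\}$ can be absorbed.
\end{proof}

\subsection*{Solutions on cylinders}

Let $A\subset\R^n$, let $j\ge0$ with $n+j\ge3$, and write $z\in\R^j$. A solution on $A\times\R^j$ is \emph{bell shaped} if, for each $i$, it is even in $z_i$, nonincreasing in $|z_i|$ and stable in $\{z_i\ne0\}$. Stability means $p\int u^{p-1}\phi^2\le\int|\nabla\phi|^2$ for test functions $\phi$ supported there. These properties pass to limits. We call $A$ \emph{$j$-free} if zero is the only bell shaped solution on $A\times\R^j$. Thus $0$-free means that $A$ has no nonzero solution.

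\begin{lemma}\label{decay}
Suppose Poincar\'e's inequality holds on $H^1_0(A)$. Let $u$ be a solution on $A\times\R^j$ which is locally in $H^1_0$ and is stable in $\{z_i>0\}$. Then the integral of $e(u)$ over a unit ball at height $z_i\ge4$ is at most $Ce^{-\gamma z_i}$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Taking $\phi=u\zeta$ and using the equation gives
\[
\int|\nabla(u\zeta)|^2+u^{p+1}\zeta^2\le C\int u^2|\nabla\zeta|^2 .
\]
With $\zeta$ a high power of a cutoff, H\"older's inequality bounds $\int u^{p+1}$ on unit balls at height at least $2$. Now take $\zeta=\chi(z_i)e^{-\gamma|\cdot-x_0|}$, where $\chi$ rises from $0$ to $1$ on $[2,3]$, and use Poincar\'e's inequality with $\gamma$ small.
\end{proof}

\begin{prop}\label{sym}
Let $A$ be smooth, bounded and connected, and write $(x,s,z)\in A\times\R\times\R^j$. Let $u\ne0$ be a solution which is bell shaped in $z$ and satisfies $\int_{\{s<0\}}e(u)<\infty$. Then a translate of $u$ is bell shaped in $(s,z)$.
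\end{prop}

\begin{proof}
Write $x'=(x,z)$ and $f=u^p$. The Green function has the form $G(x',y',s-s')$. By the product formula for the heat kernel it is even in $s-s'$ and strictly decreasing in $|s-s'|$. The energy per unit length in $s$ is bounded, by Theorem B and Lemma \ref{decay}, so $u$ is the Green potential of $f$.

Let $\psi(s)=\arctan s-\frac\pi2$. Since $\psi(+\infty)=0$ and the energy is finite at $-\infty$, we may use $X=\psi\,\partial_s$ in (\ref{poh}). This gives $\int\psi'(u_s^2-\frac12|\nabla u|^2+F(u))=0$. If $g$ is bounded with compact support and $v$ is its potential, then
\[
\frac12\iint g\,g\,(\psi(s)-\psi(s'))\,\partial_sG=\int g\,\psi\, v_s=\int\psi'\Big(v_s^2-\frac12|\nabla v|^2\Big).
\]
The kernel on the left has one sign. Letting $g$ increase to $f$, we obtain
\begin{equation}\label{virial}
\frac12\iint f f\,(\psi(s)-\psi(s'))(-\partial_sG)=\int\psi'F(u).
\end{equation}

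Now write $f=\int_0^\infty1_{\{u>t\}}\,d(t^p)$. On almost every line parallel to the $s$ axis, $u$ is continuous by Theorem B(c), and its lower limit at $-\infty$ is zero. So $\{u>t\}$ meets the line in a union of intervals $I=(\alpha,\beta)$ with $\alpha$ finite. Below, summing over intervals includes integrating in $dx'\,d(t^p)$. Let $c_I\in(-\infty,\infty]$ be the center of $I$ and put $\psi_I=\psi(c_I)$. For an interval $J$ on the line over $y'$ put $k_J(s)=\int_JG(x',y',s-s')\,ds'$. The sum of the $k_J$ is $u(x',\cdot)$.

For $s\in I$ and $s'\in J$ split
\[
\psi(s)-\psi(s')=(\psi(s)-\psi_I)-(\psi(s')-\psi_J)+(\psi_I-\psi_J).
\]
Integrated against $-\partial_sG$ over $I\times J$, the first term gives
\[
\int_I\psi'k_J-(\psi(\beta)-\psi_I)k_J(\beta)-(\psi_I-\psi(\alpha))k_J(\alpha).
\]
These three expressions each have one sign and are summable. Since $u=t$ at finite endpoints, the sum over $J$ is $\int_I\psi'(u-t)$. Summing this over $I$ gives $\int\psi'F(u)$. The second term contributes the same amount. Comparing with (\ref{virial}), we see that the numbers
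\[
(\psi_I-\psi_J)\,(k_J(\alpha)-k_J(\beta))
\]
sum to zero. But $k_J$ decreases strictly with the distance from $c_J$, and is increasing if $c_J=\infty$. So each of these numbers is positive unless $c_I=c_J$. Hence almost all intervals have the same center $c$.

It follows that $u$ is nondecreasing for $s<c$, and symmetric about $c$ if $c$ is finite. For $h>0$ the function $w=u(x',s+h)-u(x',s)$ is nonnegative in $\{s<c-h\}$, is not zero, and satisfies $-\Delta w\ge pu^{p-1}w$. Therefore $u$ is stable in $\{s<c\}$. If $c=\infty$, Lemma \ref{decay} applied to distant half spaces gives $u=0$. So $c$ is finite.
\end{proof}

\subsection*{Pinched domains and their openings}

A bounded open set $A\subset\R^n$, $n\ge3$, is \emph{pinched} if it is smooth except at finitely many \emph{vertices}. Near a vertex, taken to be the origin, we require $A$ to be the image of the cone over a smooth open set $\Sigma\subset S^{n-1}$ under a map $\Phi$ with $|D^k(\Phi-\mathrm{id})|\le C_k|x|^{2-k}$. The \emph{link} $\Sigma$ may be disconnected. We never include vertices in $\Gamma$.

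Let $r$ be the distance in $A$ to a vertex, and let $u$ be a solution on $A\times\R^j$. By Theorem B(a), the integral of $e(u)+u^2r^{-2}$ over $\{t<r<2t\}$ and a unit ball in $z$ is at most $Ct^{n-2-2m}$. So $u$ has locally finite energy and is locally in $H^1_0$.

A \emph{tangent solution} at a point $q$ is a limit of $t^mu(q+t\,\cdot)$ along a sequence $t\to0$. Such limits exist by Theorem B(d).

\begin{lemma}\label{tangent}
Tangent solutions at an interior point, or at a vertex of a pinched domain, are homogeneous of degree $-m$. The same holds at the point $(q,0)$, with $q$ a vertex, for a bell shaped solution on $A\times\R^j$, provided the link at $q$ lies in a sufficiently small spherical cap.
\end{lemma}

\begin{proof}
This is Pacard's monotonicity argument. Let $x$ denote all the coordinates, let $\zeta$ be a cutoff in $\log|x|$, and suppose first that $\Phi=\mathrm{id}$. Use the tangent field $\zeta|x|^{-d}x$ in (\ref{poh}), and test the equation with $m\zeta|x|^{-d}u$. Together these express
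\[
d\int\zeta\,|x|^{-d-2}(x\cdot\nabla u+mu)^2
\]
by terms supported on the two annuli where $\zeta'\neq0$. These terms are bounded by Theorem B(a). For general $\Phi$ we transport the field by $\Phi$. This adds errors of relative size $O(|x|)$, which are summable over dyadic annuli. So the integral converges at the origin, and tangent solutions are homogeneous.

If $j\ge1$ we must also cut off near the edge $\{q\}\times\R^j$, at points with $z\ne0$. For a small link, Hardy's inequality holds with weight $r^{-2}$ and a small constant. Let $\chi$ be a cutoff supported where some $z_i\ne0$. Use the first inequality in the proof of Lemma \ref{decay} with $\zeta=\chi\min(r^{-1},K)$, and let $K\to\infty$. We find that $\int\chi^2r^{-2}(e(u)+u^2r^{-2})$ is finite, so the errors from cutting off the edge tend to zero.
\end{proof}

We \emph{open} a vertex at scale $b>0$ as follows. Choose a smooth function $\phi$ on the sphere, positive exactly on $\Sigma$, with $0$ as a regular value. Choose a smooth $\chi$ with $\chi(0)>\max|\phi|$, $\chi'<0$ on $[0,1)$ and $\chi=0$ on $[1,\infty)$. Replace the cone by
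\[
\{0\}\cup\{x:\ \phi(x/|x|)+\chi(|x|/b)>0\}.
\]
This set is smooth and star shaped, and it agrees with the cone outside $B_b$. Opening all vertices gives a smooth domain $A^b$.

We need one planar domain of a similar kind. Use the coordinates $(\sigma,y)\mapsto(R+y)e^{i\sigma/R}$ in the plane, where $R$ is large and fixed, depending only on $p$. A \emph{horseshoe} is a set
\[
A=\{0<\sigma<2\pi R,\ -h_-(\sigma)<y<h_+(\sigma)\}
\]
which is a small smooth perturbation of the ellipse $(\sigma-\pi R)^2(\pi R)^{-2}+y^2<1$, with the same ends $P_0=(0,0)$ and $P_1=(2\pi R,0)$. It is strictly convex in the coordinates $(\sigma,y)$. In the plane its two ends touch at a single point $P$.

To open a horseshoe, replace $h_\pm$ by $\eta_b(h_\pm)$, where $\eta_b$ is smooth, convex, constant near $0$ and equal to the identity on $[b,\infty)$. The result $A^b$ is a smooth annular domain, and $y\partial_y$ points outward on its boundary. Take $\sigma$ modulo $2\pi R$. Near $P$ we have $0\le\sigma h_\pm'\le h_\pm$, and also $\eta_b(t)\ge t\eta_b'(t)$. So near $P$ the field $\sigma\partial_\sigma+y\partial_y$ points outward as well. The metric is $(1+y/R)^2d\sigma^2+dy^2$. Hence the symmetric gradients of these two fields differ by $O(1/R)$ from their Euclidean values in $(\sigma,y)$.

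\begin{prop}\label{open}
Let $A$ be a pinched domain, or let $A$ be a horseshoe and $j=1$. Suppose $u_b$ are nonzero bell shaped solutions on $A^b\times\R^j$ for a sequence $b\to0$. Then a subsequence converges, away from the vertices or from $P$, to a nonzero bell shaped solution on $A\times\R^j$. In particular, if a pinched domain $A$ is $j$-free, then so is $A^b$ for small $b$.
\end{prop}

\begin{proof}
Let $r$ be the distance to the vertices, or to $P$, and put $\rho=\frac14(\min(r,1)+b)$. Hardy's inequality holds uniformly in $b$. For $n\ge3$ it is the usual one. For the horseshoe it holds because every small circle about $P$ of radius greater than $b$ meets the complement of $A^b$. The geometry is bounded outside $Z=\{r\le10b\}$. By Lemma \ref{decay}, $u=u_b$ decays exponentially in $z$, and $E=\int e(u)$ is finite.

Let $X_0$ be the local dilation field, multiplied by a fixed cutoff near the vertices or near $P$, and put $X=(X_0,z)$. Then $X\cdot\nu\ge0$ and $DX$ is bounded. The symmetric part of $DX$ is close to the identity on $\{\rho<\rho_0\}$, for some $\rho_0$ independent of $b$. For $DX=I$ the left side of (\ref{poh}) equals $(1-(n+j)\kappa)E/2$, and $(n+j)\kappa>1$. So (\ref{poh}) gives
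\[
E\le C\int_{\{\rho\ge\rho_0\}}e(u).
\]
Suppose that $[u]\le\E$ wherever $\rho\ge\rho_1$, where $10b\le\rho_1<\rho_0$. Lemma \ref{agmon} with $W=\max(1,\rho/\rho_1)^\gamma$ then gives $E\le C(\rho_1/\rho_0)^{2\gamma}E$. This is false for some small $\rho_1$ independent of $b$. So $[u_b]>\E$ at a point where $\rho\ge\rho_1$, and by monotonicity we may take $z=0$ there. The limit given by Theorem B(d) is therefore not zero.
\end{proof}

\subsection*{Spindles}

Fix a smooth function $g$, positive on $(0,1)$, with $g(s)=s$ near $0$ and $g(s)=1-s$ near $1$. The \emph{spindle} over a smooth bounded domain $A\subset\R^n$ is the pinched domain
\[
S_\theta(A)=\{(x,s)\in\R^{n+1}:\ 0<s<1,\ x\in\theta g(s)A\}.
\]
We call its two vertices the tips. A solution is \emph{singular} at a vertex if it has a nonzero tangent solution there.

\begin{prop}\label{spindle}
Let $S_k=\Phi_k(S_{\theta_k}(A_k))$, where $\theta_k\to0$, $A_k\to A$ and $\Phi_k\to\mathrm{id}$ smoothly, and $\Phi_k-\mathrm{id}$ vanishes to infinite order at the tips. Suppose $A$ is connected and $(j+1)$-free. Then the following hold for large $k$.
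\begin{itemize}
\item[(i)] Every nonzero bell shaped solution on $S_k\times\R^j$ is singular at $(q,0)$ for both tips $q$.
\item[(ii)] If $n+j\ge3$ and $A$ is also $j$-free, then $S_k$ is $j$-free.
\end{itemize}
\end{prop}

\begin{proof}
We use the coordinates given by $\Phi_k$ and take $\rho=\theta_kg(s)$. Hardy's inequality follows from Poincar\'e's inequality on cross sections, and the geometry is bounded everywhere. Rescaled by $\rho$ about any sequence of points, the domains converge to $A\times\R\times\R^j$. Let $\E$ be given by Lemma \ref{agmon}, both for these domains and for the limiting cylinder with $\rho=1$.

(i) Let $u_k\ne0$ be bell shaped. Let $M_k(s)$ be the maximum of $[u_k]$ over the section at $s$, which is attained at $z=0$. Lemma \ref{agmon} with $W=1$ shows that $M_k>\E$ somewhere. We claim that $\limsup_{s\to0}M_k(s)\ge\E$ for large $k$.

If not, then along a subsequence there is a first $s_k>0$ with $M_k(s_k)=\E$. Rescale there. In the limit we get a nonzero solution $u$ on $A\times\R\times\R^j$, bell shaped in $z$, with $[u]\le\E$ for $s\le0$. Lemma \ref{agmon} with $W=e^{-\gamma|\cdot-x_0|}$ shows that the local energy of $u$ decays exponentially as $s\to-\infty$. By Lemma \ref{decay} it also decays exponentially in $z$. Proposition \ref{sym} now contradicts the fact that $A$ is $(j+1)$-free. This proves the claim, so there is a nonzero tangent solution. The other tip is treated in the same way.

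(ii) Suppose not. By the claim and Lemma \ref{tangent}, there is a homogeneous bell shaped solution $U_k$ on $\{x\in\theta_ksA_k\}\times\R^j$ with $[U_k]\ge\E$ at a point where $s=1$ and $z=0$. Rescale by $\theta_k$ there. For the rescaled function $v_k$, homogeneity reads
\[
\partial_sv_k+\theta_k\big((x,s,z)\cdot\nabla v_k+mv_k\big)=0 .
\]
So the limit is independent of $s$. It is a nonzero bell shaped solution on $A\times\R^j$, which is a contradiction.
\end{proof}

\subsection*{Proof of the theorems}

For a horseshoe $A$, we regard $(P_0,0)$ and $(P_1,0)$ as two vertices of $A\times\R$ whose links are hemispheres. Lemma \ref{tangent} applies at each of them. The induction starts from the following two statements.

\begin{itemize}
\item[(G1)] There is a horseshoe $A$ such that no solution on $A\times\R$ is singular at both vertices and tends to zero uniformly as $|z|\to\infty$.
\item[(G2)] Let $A\subset\R^2$ be a smooth bounded domain and let $\theta>0$. There are a domain $A'$ arbitrarily close to $A$ and a map $\Phi$ arbitrarily close to the identity, with $\Phi-\mathrm{id}$ vanishing to infinite order at the tips, such that no solution on $\Phi(S_\theta(A'))$ is singular at both tips.
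\end{itemize}

\begin{thmP}[Theorem \ref{main} up to two conditions in dimension three]
Suppose that (G1) and (G2) hold. Then Theorem \ref{main} holds.
\end{thmP}

\begin{proof}
\emph{Step 1. There is a smooth annular domain $A_2\subset\R^2$ which is $j$-free for all $j\ge1$.}

Take $A$ from (G1). For $j\ge2$ use $X=y\partial_y+z\cdot\partial_z$ in (\ref{poh}). The left side is at most $(1-3\kappa+O(1/R))\int u^{p+1}$. So every $A^b$ is $j$-free.

Suppose that $A^b$ is not $1$-free for a sequence $b\to0$, and let $u_b\to u\ne0$ be as in Proposition \ref{open}. The singular set of $u_b$ has zero length, so by monotonicity it lies in $\{z=0\}$. We use Farina's argument \cite{Fa} in $\{z\neq0\}$. Test stability with $u_b^{(p+1)/2}\zeta$ and the equation with $u_b^p\zeta^2$. Since $4p^2>(p+1)^2$, this bounds $\int u_b^{2p}$ on unit balls away from $\{z=0\}$, whatever the domain. The extension of $u_b$ by zero satisfies $-\Delta u_b\le u_b^p$ in $\R^3$, so it is bounded there. By scaling, $u_b\le C|z|^{-m}$.

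Hence $u\le C|z|^{-m}$. So $u$ is $C^2$ up to the lines $\{P_i\}\times\R$ where $z\ne0$, and it decays exponentially in $z$. By (G1), $u$ is not singular at one of the vertices, say $(P_1,0)$. If $r$ is the distance to that vertex, then $u=o(r^{-m})$ by Theorem B(d). The functions $r^{-1/p}$ and $r^{-1/2}$ are then supersolutions of $-\Delta-u^{p-1}$ near the vertex. Comparison with $Cr^{-1/p}+\delta r^{-1/2}$, followed by $\delta\to0$, gives $u\le Cr^{-1/p}$. Thus $u^p\in L^2$, and $u$ is regular at $(P_1,0)$.

Now use $X=\sigma\partial_\sigma+y\partial_y+z\partial_z$ in (\ref{poh}). It points outward by convexity. It vanishes at $(P_0,0)$, so cutting off that vertex costs nothing. We obtain $0\le(1-3\kappa+O(1/R))\int u^{p+1}$, a contradiction. We may therefore take $A_2=A^b$ with $b$ small.

\emph{Step 2. For $3\le n\le N$ there is a smooth annular domain $A_n\subset\R^n$ which is $j$-free for $0\le j\le N-n$.}

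For $n=3$, take $\theta_k\to0$ and choose $S_k$ by (G2), with cross sections tending to $A_2$ and $\Phi_k\to\mathrm{id}$. For large $k$ the set $S_k$ is $0$-free by Proposition \ref{spindle}(i). It is $j$-free for $1\le j\le N-3$ by Proposition \ref{spindle}(ii). Let $A_3=S_k^b$ with $b$ small, and apply Proposition \ref{open}.

Given $A_n$ with $3\le n<N$, Proposition \ref{spindle}(ii) shows that $S_\theta(A_n)$ is $j$-free for $0\le j\le N-n-1$ when $\theta$ is small. Let $A_{n+1}=S_\theta(A_n)^b$ with $b$ small.

An isotopy from $A_n$ to a round annulus carries the whole construction with it. In the round case the opened spindle is the region between two nested spheres of revolution. So each $A_n$ is isotopic to an annulus.

\emph{Step 3.} The domain $\Om=A_N$ has no nonzero solution. Suppose there were nonzero solutions $u_k$ for exponents tending to $p$ and domains tending to $\Om$. By Theorem B(d) they would tend to zero in $L^1$. Lemma \ref{agmon} with $\rho=W=1$ would then give $u_k=0$ for large $k$.
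\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $q$ be the center of $B$, regarded as a vertex of $\mathcal D$. The field $x-q$ in (\ref{poh}) shows that $\mathcal D$ is $0$-free. Step 2 provides arbitrarily thin $0$-free spindles in $\R^N$ with annular cross section. Place $h$ small similar copies of one of them in $B$, on the far side of the tangent plane at $q$, with one tip at $q$ and with distinct axes.

The union of $\mathcal D$ and these copies is a pinched domain, because the straightening maps at $q$ can be combined by cutoffs in $x/|x|$. It is $0$-free, since each component is. Its opening is $0$-free by Proposition \ref{open}. The opening joins the spindles to $\mathcal D$ and detaches their $h$ holes from the outer boundary, so it is a ball with $h$ holes.
\end{proof}

\section{Non existence of singular solutions in dimension three}

In this section $n=3$, $d=1-2m$ and $\mu=m(1-m)$. The function $U=r^{-m}\omega$ solves the equation on the cone over $\Sigma\subset S^2$ when
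\begin{equation}\label{link}
-\Delta_{S^2}\omega+\mu\omega=\omega^p\ \mbox{ in }\Sigma,\qquad\omega=0\ \mbox{ on }\partial\Sigma .
\end{equation}
Put $\LL_\omega=-\Delta_{S^2}+\mu-p\omega^{p-1}$. If $\omega>0$ this operator has a negative eigenvalue, because $\LL_\omega\omega=(1-p)\omega^p$. We call $\Sigma$ \emph{non degenerate} if $\LL_\omega$ has trivial kernel for every positive solution $\omega$.

\begin{lemma}\label{links}
\begin{itemize}
\item[(a)] The sphere is non degenerate.
\item[(b)] The hemisphere is non degenerate. There $\LL_\omega$ has exactly one negative eigenvalue. It is less than $-8$, and its eigenfunction is rotationally symmetric.
\item[(c)] Every smooth domain in $S^2$ has arbitrarily small smooth perturbations which are non degenerate.
\end{itemize}
\end{lemma}

The proof is in the appendix. Now consider an interior point, or a vertex with a connected non degenerate link. Tangent solutions there are homogeneous, and their singular sets have zero length. So they are smooth away from the origin, and the convergence is $C^{2,1/2}$ on annuli. The tangent solutions at the point form a connected set, while nonnegative solutions of (\ref{link}) are isolated. Hence the tangent solution is unique. It also follows that interior singular points are isolated and do not accumulate at vertices.

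\begin{prop}\label{generic}
Statements (G1) and (G2) hold.
\end{prop}

\begin{proof}
We treat two cases together. In case I, $\Om=S_\theta(A')$, where by Lemma \ref{links}(c) we have chosen $A'$ so that the links are non degenerate. In case II, $\Om=A\times\R$, where $A$ is the elliptical horseshoe. Put one vertex at the origin.

In case I, a field $\eta$ is \emph{admissible} if it is smooth with compact support in $\R^3\setminus\{0\}$. In case II, it is admissible if it is a smooth field in the variables $(\sigma,y)$, independent of $z$, with compact support in $\R^2\setminus\{0\}$. It then acts only on the end $P_0$.

Take a countable dense family of admissible fields, and all their rescalings $\eta(2^kx)$ with $k$ large. List these as $\xi_1,\xi_2,\dots$, multiplied by positive constants so that $\|\xi_i\|_{C^i}\le1$. For small $a\in\ell^1$ put
\[
\Phi_a=\mathrm{id}+\sum a_i\xi_i,\qquad\Om_a=\Phi_a(\Om).
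\]
The map $\Phi_a$ is smooth and agrees with the identity to infinite order at the vertices. Call a solution on $\Om_a$ \emph{bad} if it is singular at both vertices and, in case II, tends to zero as $|z|\to\infty$. We show that the set of $a$ admitting a bad solution is meager.

\medskip
\emph{Step 1. The linearized problem.} Let $u$ be a bad solution on $\Om_a$. It has finitely many interior singular points $x_1,\dots,x_l$. Let $\varrho$ be the distance to these points and the vertices, truncated at $1$. Let $\XX$ consist of the functions which vanish on the boundary and are $O(\varrho^{-m})$ in the $C^{2,1/2}$ norm taken at scale $\varrho$. Define $\YY$ in the same way with $\varrho^{-m-2}$ and $C^{0,1/2}$, without a boundary condition. Put $L=-\Delta-pu^{p-1}$.

At a singular point with tangent solution $U=r^{-m}\omega$, the model operator is
\begin{equation}\label{model}
L_U(r^{-m}v)=r^{-m-2}(-v_{tt}-d\,v_t+\LL_\omega v),\qquad t=\log r .
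\end{equation}
Zero is not an eigenvalue of $\LL_\omega$, so (\ref{model}) has no purely imaginary characteristic exponent. It is therefore invertible on bounded H\"older functions of $(t,x/|x|)$. In case II, $-\Delta$ is invertible on bounded H\"older functions on the cylinder. Patching these inverses shows that $L:\XX\to\YY$ is Fredholm, as in \cite{LM}.

Let $B_i$ be a small ball about $x_i$. Since $u$ is stationary, the force
\[
T_i(u)=\int_{\partial B_i}\partial_\nu u\,\nabla u-\Big(\frac12|\nabla u|^2-F(u)\Big)\nu
\]
vanishes. Put $[v,w]_i=\int_{\partial B_i}(v\,\partial_\nu w-w\,\partial_\nu v)$. By Stokes' theorem on $\partial B_i$, the derivative of $T_i$ at $u$ is $w\mapsto[\nabla u,w]_i$. Moving the sphere does not change $T_i(u)$, so $[\nabla u,\partial_ku]_i=0$ for $k=1,2,3$.

Let $\chi_i$ be a cutoff equal to $1$ near $\overline{B_i}$. Let $\hat\XX$ be the space of functions
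\[
w=w_0+\sum\chi_i\,c_i\cdot\nabla u,\qquad w_0\in\XX,\ c_i\in\R^3,
\]
which satisfy $[\nabla u,w]_i=0$ for all $i$. Then $L:\hat\XX\to\YY$ is also Fredholm. Suppose that $w^1,w^2\in\hat\XX$, and that $f^k=Lw^k$ vanish on the balls $B_i$ and decay exponentially in case II. Then
\begin{equation}\label{green}
\int f^1w^2=\int f^2w^1 .
\end{equation}
Indeed, two functions of size $\varrho^{-m}$ produce a flux $O(r^{d})$ through a sphere of radius $r$. The terms involving $\nabla u$ vanish by the relations above. In case II, $w^k$ decays exponentially because $f^k$ and $u$ do.

Let $\xi$ be one of the $\xi_i$, viewed as a velocity of $\partial\Om_a$. Let $H$ be the bounded harmonic function with boundary values $\xi\cdot\nabla u$. Fix a cutoff $\chi$ which vanishes on the $B_i$ and equals $1$ outside slightly larger balls. We call $\xi$ \emph{solvable} if $L(\chi H)\in L\hat\XX$.

\medskip
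\emph{Step 2. Some $\xi_i$ is not solvable.} Suppose that all of them are. Fix $\eta^1,\eta^2$ in the dense family, and consider the fields $\delta\,\eta^k(x/\delta)$, where $\delta\to0$ through powers of $2$. Fix $\beta\in(1-m,1)$. The function $|x|^{-\beta}$ is superharmonic, so the maximum principle gives
\[
|H^k|\le C\delta^{-m}\min\big(1,(\delta/|x|)^\beta\big).
\]
It also gives $|H^k|\le C\delta^{\beta-m}$ outside a fixed neighborhood of the vertex in its own sheet. Since $u^{p-1}$ vanishes to order $p-1$ on the boundary, $f^k=L(\chi H^k)$ is bounded in $\YY$. The range of $L$ is closed, so we can solve $Lw^k=f^k$ with $w^k$ bounded in $\hat\XX$.

Divide (\ref{green}) by $\delta^d$, rescale by $\delta$ and pass to a subsequence. The region away from the vertex contributes $O(\delta^{\beta-m-d})\to0$. Near the vertex the rescaled integrands are bounded by $Cr^{-2-m}\min(1,r^{-\beta})$, which is integrable. So (\ref{green}) holds on the tangent cone, where now
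\[
f^k=L_UH^k,\qquad L_Uw^k=f^k,\qquad|w^k|\le Cr^{-m}.
\]
Here $w^k$ vanishes on the boundary, and $H^k$ is harmonic with boundary values $\eta^k\cdot\nabla U$.

Expand $f=r^{-m-2}\sum g_j(t)\phi_j$ and $w=r^{-m}\sum v_j(t)\phi_j$ in eigenfunctions of $\LL_\omega$, with eigenvalues $\lambda_j$. Then $v_j$ is the bounded solution of $-v''-dv'+\lambda_jv=g_j$, and
\[
\int f^1w^2=\sum_j\int e^{dt}g^1_jv^2_j\,dt .
\]
If $\lambda_j>0$, the $j$th term has the kernel $c\,e^{d(t+t')/2}e^{-c'|t-t'|}$, so it is symmetric in $f^1$ and $f^2$. If $\lambda_j<0$, both homogeneous solutions $y_1,y_2$ decay as $t\to+\infty$. Normalizing their Wronskian to be $e^{-dt}$, we have
\[
v_j(t)=-\int_{-\infty}^te^{dt'}\big(y_1(t')y_2(t)-y_1(t)y_2(t')\big)g_j(t')\,dt' .
\]
Put $\psi_{j,1}=r^{-m}y_1\phi_j$ and $\psi_{j,2}=r^{-m}y_2\phi_j$. Then (\ref{green}) becomes
\begin{equation}\label{sympl}
\sum_{\lambda_j<0}\Big(\int f^1\psi_{j,1}\int f^2\psi_{j,2}-\int f^1\psi_{j,2}\int f^2\psi_{j,1}\Big)=0 .
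\end{equation}
Let $\mathcal N\ne\{0\}$ be the span of these functions. Its elements satisfy $L_U\psi=0$, and their orders of growth lie between $r^{m-1}$ and $r^{-m}$. Since $\beta>1-m$, Green's formula gives
\[
\int f^k\psi=\int_{\partial}(\eta^k\cdot\nu)\,\partial_\nu U\,\partial_\nu\psi,\qquad\psi\in\mathcal N .
\]
The left side of (\ref{sympl}) is a non degenerate skew form in these moments. So we have a contradiction once we show that no nonzero $\psi\in\mathcal N$ makes the last integral vanish for all admissible $\eta$.

In case I, such a $\psi$ has $\partial_\nu\psi=0$ by Hopf's lemma for $\omega$. It is therefore zero, by unique continuation.

In case II, Lemma \ref{links}(b) shows that $\mathcal N$ is spanned by the real and imaginary parts of $r^\gamma\phi_1$, where $\gamma=-\frac12+i\tau$ and $\tau\ne0$. On the boundary plane, $\partial_\nu U\,\partial_\nu(r^\gamma\phi_1)$ is a nonzero multiple of $r^{\gamma-m-2}$, and $\eta\cdot\nu$ is an arbitrary test function of $y\ne0$. We have
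\[
\int_\R(y^2+z^2)^{\frac{\gamma-m-2}2}dz=\sqrt\pi\,\frac{\Gamma(\frac{m+1-\gamma}2)}{\Gamma(\frac{m+2-\gamma}2)}\,|y|^{\gamma-m-1}.
\]
The constant is not zero, so the real and imaginary parts are linearly independent functions of $y$. This completes Step 2.

\medskip
\emph{Step 3. Sard's theorem.} Fix $\bar a$ and distinct points $\bar x_1,\dots,\bar x_l\in\Om_{\bar a}$. For $(a,x)$ near $(\bar a,\bar x)$, choose diffeomorphisms $\Theta:\Om_{\bar a}\to\Om_a$ depending smoothly on $(a,x)$. We take them equal to $\Phi_a\Phi_{\bar a}^{-1}$ near the boundary, and to the translation by $x_i-\bar x_i$ near $\bar x_i$. Countably many such charts cover all bad solutions.

In a chart, put $v=u\circ\Theta$ and $Y=(v,x)$. The equation and the conditions $T_i=0$ take the form $\mathcal G(Y,a)=0$, with values in $\YY\times\R^{3l}$. Near a bad solution $\mathcal G$ is $C^\infty$. To see this, note that $w\mapsto w/v$ is bounded from $\XX$ to the scale invariant H\"older space, by Hopf's lemma and the positivity of the tangent solutions, and that $(v+w)^p=v^p(1+w/v)^p$.

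In case II the two ends need a modification. Let $(\lambda_a,\varphi_a)$ be the first Dirichlet eigenpair of the cross section. For large $|z|$, include in $\Theta$ the dilation of $z$ that keeps $\sqrt{\lambda_a}\,z$ fixed. On each end write $u=c_\pm\varphi_ae^{-\sqrt{\lambda_a}|z|}+u_0$, where $c_\pm>0$. Treat $c_\pm$ as further unknowns, and place $u_0$ and the equation in spaces with a slightly faster exponential decay. The quotient $w/v$ is then bounded on the ends, and $\mathcal G$ is again smooth.

In both cases $D_Y\mathcal G$ is Fredholm at a bad solution. The bad solutions in a chart form a separable set, because each converges at its singular points to some of countably many profiles.

Suppose that $\partial_{a_i}\mathcal G$ lies in the range of $D_Y\mathcal G$. The corresponding variation $\dot u$ of $v\circ\Theta^{-1}$ satisfies $L\dot u=0$, equals $-\xi_i\cdot\nabla u$ on the boundary, and has zero linearized forces. So $\dot u+\chi H\in\hat\XX$, and $\xi_i$ is solvable. By Step 2, at every bad solution some $\partial_{a_i}\mathcal G$ lies outside the range.

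Now consider the bad solutions at which $\dim\ker D_Y\mathcal G=k$. Fix one of them and such an index $i$, and let $\Pi$ be a projection onto the sum of the range and $\R\,\partial_{a_i}\mathcal G$. By the implicit function theorem, $\{\Pi\mathcal G=0\}$ is locally a smooth manifold with coordinates $(c,a')$. Here $c\in\R^k$, and $a'$ consists of the components of $a$ other than $a_i$. On it $a_i=\alpha(c,a')$ for a smooth function $\alpha$.

At every nearby bad solution with a $k$ dimensional kernel, that kernel is the tangent space of the slice where $a'$ is constant. Hence $\nabla_c\alpha=0$ there. Let $(c,a')$ range over a small closed ball. The set of points $(\alpha(c,a'),a')$ with $\nabla_c\alpha=0$ is closed. By Sard's theorem it meets each line in the $a_i$ direction in a null set, so it is nowhere dense. By separability, countably many such sets cover all parameters with a bad solution. Baire's theorem completes the proof.
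\end{proof}

Theorem 1$'$ and Proposition \ref{generic} together prove Theorem \ref{main}.

\section{Appendix}

\begin{proof}[Proof of Theorem B]
We use three known facts. The first two concern a solution in $B_{2r}$.
\begin{itemize}
\item[(F1)] $r^{-n}\int_{B_{3r/2}}u\le C\inf_{B_r}u\le Cr^{-m}$ and $\int_{B_r}u^p\le Cr^{d+m}$. These are the test function and weak Harnack estimates for supersolutions.
\item[(F2)] There is $\E_1>0$ such that $\int_{B_{2r}}e(u)\le\E_1r^d$ implies $u\le Cr^{-m}$ in $B_r$. See \cite{Pac} and \cite{WW}.
\item[(F3)] If $S$ is a matrix valued measure with $\dv S=0$, and $dS/d|S|$ has rank at least $\ell$ almost everywhere, then $|S|\ll\HH^\ell$. See \cite[Section 3]{ADHR}.
\end{itemize}
In the compactness arguments below $p$ may vary along the sequence, which gives the stated uniformity.

\medskip
\emph{Step 1. Concentration.} Let $u_k$ be solutions in a ball and let $\Lambda_k>0$. Suppose that $e(u_k)/\Lambda_k$ converges to a Radon measure $\nu$, and that $u_k^2/\Lambda_k\to0$ in $L^1_{loc}$. We claim that $\nu\ll\HH^{n-2}$.

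Let $Q$ be a limit of $\nabla u_k\otimes\nabla u_k/\Lambda_k$. Since $\frac12\Delta u_k^2=|\nabla u_k|^2-u_k^{p+1}$, the measures $u_k^{p+1}/\Lambda_k$ converge to $\tr Q=\nu/2$. By (\ref{poh}), $S=\kappa(\tr Q)I-Q$ is divergence free. Its trace is $(n\kappa-1)\nu/2$, so $|S|$ is comparable with $\nu$. On the kernel of $dS/d\nu$, the nonnegative matrix $dQ/d\nu$ equals $\kappa$ times its trace. As $\kappa>\frac13$, this kernel has dimension at most $2$. The claim follows from (F3).

In particular, suppose that the energies are locally bounded and that $u_k\to0$ in $L^1$. Take $\Lambda_k=1$. By (F2), $\nu$ is carried by a set of locally finite $\HH^d$ measure, and $d<n-2$. So $e(u_k)\to0$ in $L^1_{loc}$.

\medskip
\emph{Step 2. The interior bound.} Let $B$ be a ball of radius $r$ such that $u$ is a solution in $10B$. Put
\[
\mathsf E(B)=r^{-d}\int_Be(u),\qquad\mathsf Q(B)=r^{-d-m}\int_{2B}u^p\le C .
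\]
Fix a large constant $D>11^n$, and call $B$ \emph{doubling} if $\int_{10B}e(u)\le D\int_Be(u)$. We claim that there are $\Lambda,c>0$ with the following property. For every doubling ball $B$ with $\mathsf E(B)\ge\Lambda$ there is a doubling ball $B'$ of radius $\tau r$, with $\tau\le\frac12$ and $10B'\subset2B$, such that
\begin{equation}\label{step}
c\,\mathsf E(B)\le\mathsf E(B')\le\tau^{7m/4}\mathsf E(B),\qquad\frac{\mathsf E(B')}{\mathsf Q(B')}\ge\tau^{5m/4}\frac{\mathsf E(B)}{\mathsf Q(B)} .
\end{equation}

If not, there are counterexamples $u_k$ with $B=B_1$, $c=1/k$ and $\Lambda_k=\mathsf E(B_1)\to\infty$. By (F1), Step 1 applies, and $\nu(\overline{B_1})\ge1$. Since $\nu\ll\HH^{n-2}$, we have $\nu(B_\tau(x))=o(\tau^{n-2-m/4})$ for $\nu$ almost every $x$. Since $D>11^n$, for $\nu$ almost every $x$ there are arbitrarily small $\tau$ with $\nu(\overline{B_{10\tau}(x)})<D\nu(B_\tau(x))$.

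By Vitali's lemma we can choose finitely many such balls $B^i$, with the $2B^i$ disjoint and $\sum\nu(B^i)>1/(2D)$. We take their radii so small that $\tau^{m/4}\le1/(2D)$ and $10B^i\subset B_2$. For large $k$ they are all doubling and satisfy the first pair of inequalities in (\ref{step}). At least one of them has
\[
\frac{\int_{B^i}e(u_k)}{\int_{2B^i}u_k^p}\ge\frac1{2D}\,\frac{\mathsf E(B_1)}{\mathsf Q(B_1)},
\]
which gives the last inequality. This contradiction proves the claim.

By (\ref{step}), the quantity $\mathsf E^{2/7}/\mathsf Q$ does not decrease from $B$ to $B'$. Iterating, we reach a doubling ball with $c\Lambda\le\mathsf E<\Lambda$. On that ball $\mathsf Q$ is bounded below, by the last assertion of Step 1. So $\mathsf E^{2/7}/\mathsf Q\le C$ on the original ball, and hence $\mathsf E\le C$ there. Every ball of radius at most $1$ therefore satisfies
\[
\int_Be(u)\le D^{-1}\int_{10B}e(u)+C .
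\]
Fix a ball $B_0$ compactly contained in the domain, and let $M$ be the supremum of $\int_Be(u)$ over balls with $2B\subset B_0$. Covering each such ball by smaller ones gives $M\le C_nD^{-1}M+C$. For large $D$ this bounds $M$. By scaling, $\int_{B_r}e(u)\le Cr^d$ for every solution in $B_{2r}$.

Put $\underline u=\inf_{B_r}u$. If $r^m\underline u$ is small, then (F1), Step 1 and (F2) show that $r^mu$ is bounded. The inequalities of Harnack and Caccioppoli then apply. If it is not small we use the bound just proved. So there is $\E_0>0$ such that
\begin{equation}\label{harnack}
\int_{B_r}e(u)\le Cr^{n-2}\underline u^2,\qquad\mbox{and}\qquad\sup_{B_r}u\le C\underline u\ \mbox{ if }\ r^m\underline u\le\E_0 .
\end{equation}

\medskip
\emph{Step 3. The boundary.} Let $x$ be at a small distance $\delta$ from $\Gamma$, and let $\underline u$ be the infimum of $u$ over $B=B_{\delta/4}(x)$. The weak Harnack inequality and a barrier give $|\partial_\nu u|\ge c\,\underline u/\delta$ on $\Gamma\cap B_{2\delta}(x)$. By (\ref{harnack}),
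\[
\int_Be(u)\le C\delta\int_{\Gamma\cap B_{2\delta}(x)}(\partial_\nu u)^2 .
\]
Sum this over a Whitney covering, and use (\ref{poh}) with a field transverse to $\Gamma$. For small $\eta$ we obtain
\begin{equation}\label{layer}
\int_{B_1\cap\{\delta<\eta\}}e(u)\le C\eta\int_{\Gamma\cap B_{3/2}}(\partial_\nu u)^2\le C\eta\int_{B_2}e(u).
\end{equation}
The energy in $\{\delta\ge\eta\}$ is bounded by Step 2. Applying this on all smaller balls, and absorbing as in Step 2, proves (a). Part (b) follows from (\ref{layer}) in the layer and from (\ref{harnack}) outside it.

We also obtain a local bound on $\int_\Gamma(\partial_\nu u)^2$. When $n=3$ this gives $\underline u\le C$. By (\ref{harnack}), $u\le C$ in a collar of fixed width, and so $u$ is $C^2$ up to $\Gamma$. At an interior point near which $u$ is unbounded, (\ref{harnack}) gives $\int_{B_r}u^{p+1}\ge cr^d$ for all small $r$. This proves (c).

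\medskip
\emph{Step 4. Compactness.} Let $u_k\to u$ weakly in $H^1$, and hence strongly in $L^p$. Suppose that $r^{m-n}\int_{B_r(x)}u$ is small for some interior ball $B_r(x)$. Then the $u_k$ are bounded near $x$ by (\ref{harnack}), and they converge in $C^{2,1/2}$ there.

The remaining interior points form a relatively closed null set $Z$, at whose points $\int_{B_r}u^{p+1}\ge cr^d$. By Step 2 and Vitali's lemma, the energy of $u_k$ within distance $r$ of a compact part of $Z$ is at most $C$ times the integral of $u^{p+1}$ over that neighborhood. This tends to zero with $r$. Together with (\ref{layer}), this gives strong convergence up to the boundary.

Finally, $\partial_\nu u_k\to\partial_\nu u$ weakly in $L^2_{loc}$ by Green's formula, so (\ref{poh}) passes to the limit. For $n=3$ the convergence near $\Gamma$ follows from the bound in the collar.
\end{proof}

\begin{proof}[Proof of Lemma \ref{links}]
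(a) Since $(p-1)\mu=2(1-m)<2$, every positive solution of (\ref{link}) on $S^2$ is constant \cite[Theorem 6.1]{BV}. The eigenvalues of $\LL_\omega$ are then $\ell(\ell+1)-2(1-m)$, and none is zero.

(b) By \cite[Theorem 1.1 and Section 3]{BPV}, the positive solution $\omega$ on the hemisphere is unique, and it is a decreasing function of the polar angle $\vartheta$. By uniqueness it is the least energy solution, so $\LL_\omega$ has exactly one negative eigenvalue. This eigenvalue is simple, so its eigenfunction is rotationally symmetric. Since $\int\omega^{p+1}\ge2\int\omega^2$, it is at most $-2(p-1)<-8$.

The function $-\omega'$ is a positive solution of the linearized equation in the first angular mode, and it does not vanish at the equator. So $\LL_\omega$ is positive on all non radial modes. Suppose that $\phi\ne0$ is a radial element of the kernel. It is a second radial eigenfunction, so we may assume that it is positive for $\vartheta<\vartheta_0$ and negative for $\vartheta_0<\vartheta<\frac\pi2$. Also $\int\omega^p\phi=0$.

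Put $\eta=\omega/\cos\vartheta$. Then
\[
(\sin\vartheta\cos^2\vartheta\,\eta')'=\sin\vartheta\cos\vartheta\,\omega\,(\mu+2-\omega^{p-1}).
\]
The right side is first negative and then positive, and the quantity differentiated on the left vanishes at both ends. So $\eta$ is decreasing. It follows that $h=\cos\vartheta\,(1-\mu\omega^{1-p})$ is strictly decreasing.

The field $\sin\vartheta\,\partial_\vartheta$ is conformal, which gives $\LL_\omega(\sin\vartheta\,\omega')=2h\,\omega^p$. By Green's formula,
\[
0<2\int(h-h(\vartheta_0))\,\omega^p\phi=2\pi\,\omega'(\tfrac\pi2)\,\phi'(\tfrac\pi2)<0 ,
\]
a contradiction.

(c) Perturb $\Sigma$ by a separable Banach space of smooth fields which is dense among all smooth fields. Consider (\ref{link}) as an equation in the function and the field together. At a positive solution $\omega$, an element $\phi$ of the cokernel of its derivative satisfies $\LL_\omega\phi=0$, and $\partial_\nu\omega\,\partial_\nu\phi=0$ on $\partial\Sigma$. By Hopf's lemma and unique continuation, $\phi=0$. The Sard--Smale theorem now gives the result, as in \cite{He}.
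\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019).
\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{BPV} M.-F. Bidaut-V\'eron, A. C. Ponce and L. V\'eron, \emph{Isolated boundary singularities of semilinear elliptic equations}, Calc. Var. Partial Differential Equations 40 (2011); arXiv:0902.0449.
\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991).
\bibitem{Br} H. Brezis, \emph{Elliptic equations with limiting Sobolev exponents: the impact of topology}, Comm. Pure Appl. Math. 39 (1986).
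\bibitem{Brock} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. 172 (1995).
\bibitem{CFP} M. Clapp, J. Faya and A. Pistoia, \emph{Nonexistence and multiplicity of solutions to elliptic problems with supercritical exponents}, arXiv:1212.5137.
\bibitem{Co} J.-M. Coron, \emph{Topologie et cas limite des injections de Sobolev}, C. R. Acad. Sci. Paris 299 (1984).
\bibitem{Cow} C. Cowan, \emph{Supercritical elliptic problems on a perturbation of the ball}, arXiv:1302.0364.
\bibitem{CM} C. Cowan and A. Moameni, \emph{Supercritical elliptic problems on nonradial domains via a nonsmooth variational approach}, arXiv:2104.11286.
\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso and J. Wei, \emph{Fast and slow decay solutions for supercritical elliptic problems in exterior domains}, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem{DFM} M. del Pino, P. Felmer and M. Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003).
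\bibitem{DW} M. del Pino and J. Wei, \emph{Supercritical elliptic problems in domains with small holes}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 507--520.
\bibitem{EL} M. J. Esteban and P.-L. Lions, \emph{Existence and non-existence results for semilinear elliptic problems in unbounded domains}, Proc. Roy. Soc. Edinburgh Sect. A 93 (1982).
\bibitem{Fa} A. Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007).
\bibitem{He} D. Henry, \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, Cambridge University Press, 2005.
\bibitem{KW} J. Kazdan and F. Warner, \emph{Remarks on some quasilinear elliptic equations}, Comm. Pure Appl. Math. 28 (1975).
\bibitem{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
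\bibitem{MP} R. Molle and D. Passaseo, \emph{Nonexistence of solutions for Dirichlet problems with supercritical growth in tubular domains}, arXiv:1905.08467.
\bibitem{OAI} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 2026.
\bibitem{Pac} F. Pacard, \emph{Partial regularity for weak solutions of a nonlinear elliptic equation}, Manuscripta Math. 79 (1993).
\bibitem{Pas} D. Passaseo, \emph{Nonexistence results for elliptic problems with supercritical nonlinearity in nontrivial domains}, J. Funct. Anal. 114 (1993).
\bibitem{Re} Y. R\'eba\"{\i}, \emph{Solutions of semilinear elliptic equations with one isolated singularity}, Differential Integral Equations 12 (1999).
\bibitem{WW} K. Wang and J. Wei, \emph{Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems}, Int. Math. Res. Not. (2015).
\end{thebibliography}

\end{document}
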